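\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\begin{document}

\title{Finite time limits of the continuity method on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Gromov-Hausdorff limit of the La Nave-Tian continuity method at a finite singular time on any compact K\"ahler manifold, whether or not the volume collapses. The convergence has a polynomial rate, the limit is bi-H\"older equivalent to the normal K\"ahler space defined by the limit class, and each subvariety of it has the expected Hausdorff dimension. We also find the sharp diameter bound for the contracted fibres, and show that the scalar curvature need not be of Type I.
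\end{abstract}

\tableofcontents

\section{Introduction}

The continuity method of La Nave and Tian \cite{LaTi} is an elliptic counterpart of the K\"ahler-Ricci flow in the Analytic Minimal Model Program \cite{SoTi}. At the first singular time its metrics are expected to perform a holomorphic contraction in the Gromov-Hausdorff sense. La Nave, Tian and Zhang \cite{LaTiZh} proved this when the manifold is projective, the initial class is rational and the volume does not collapse. Here we remove all three assumptions and make the conclusion quantitative.

The proof in \cite{LaTiZh} builds peak sections on tangent cones, in the manner of Tian \cite{Ti} and Donaldson-Sun \cite{DoSu}, and so depends on noncollapsing. We use instead a partial $C^0$ estimate that is allowed to lose a power of the remaining time. This weaker estimate can be proved without tangent cones, and it still controls the metric near every fibre.

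Let $(M,\omega_0)$ be a compact connected K\"ahler manifold of dimension $n$, and normalize $c_1(M)$ to be the class of the Ricci form. By \cite{LaTi}, the equation
\begin{equation}\label{continuity}
\omega_t=\omega_0-t\Ric(\omega_t)
\end{equation}
has a smooth family of solutions for $0\le t<T$, where
$$T=\sup\{t\,|\,[\omega_0]-tc_1(M)\mbox{ is a K\"ahler class}\}.$$
We assume $T<\infty$ throughout and write $d_t$ for the distance of $\omega_t$. Conjecture 4.1 of \cite{LaTi} predicts that $(M,d_t)$ converges to the base of a holomorphic fibration of $M$, with a distance given by a K\"ahler metric off a subvariety. The known noncollapsing result is the following.

\begin{theo}[\cite{LaTiZh}]\label{old}
Suppose that $M$ is projective, $[\omega_0]$ is rational and $([\omega_0]-Tc_1(M))^n>0$. Then $(M,\omega_t)$ has a compact Cheeger-Gromov limit as $t\to T$, which is the completion of the smooth part of the limit metric and is homeomorphic to a normal projective variety. Its singular set is a subvariety of real codimension at least $2$, and its regular set is geodesically convex.
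\end{theo}

In general, the transcendental base point free theorem of Hacon and Xie \cite[Theorem 1.4]{HaXi} provides a normal compact K\"ahler space $Y$, a K\"ahler form $\eta$ on $Y$, and a surjective holomorphic map with connected fibres
\begin{equation}\label{contraction}
\Phi:M\to Y,\qquad [\Phi^*\eta]=[\omega_0]-Tc_1(M).
\end{equation}
For rational classes on projective manifolds this is Kawamata's theorem, and $Y$ is projective. Put $m=\dim Y$ and $M_y=\Phi^{-1}(y)$. The volume collapses exactly when $m<n$. Let $Y^\circ$ be the Zariski open set of smooth points of $Y$ over which $\Phi$ is a submersion, and let $M^\circ=\Phi^{-1}(Y^\circ)$. Fix a distance $d_Y$ on $Y$ that is locally Lipschitz equivalent to the Euclidean distance in local embeddings.

\begin{theo}\label{main}
Let $(M,\omega_0)$ be any compact K\"ahler manifold with $T<\infty$. Then $\omega_t\to\Phi^*\omega_T$ as currents, where $\omega_T=\eta+\ddb u_T$ has a H\"older continuous potential on $Y$ and is a smooth K\"ahler metric on $Y^\circ$. There are $C,\alpha>0$ such that:
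\begin{itemize}
\item[{\rm(1)}] The length distance of $(Y^\circ,\omega_T)$ extends to a distance $d_T$ on $Y$ with
$$C^{-1}d_Y\le d_T\le Cd_Y^{\alpha}.$$
Thus $(Y,d_T)$ is the completion of $(Y^\circ,\omega_T)$, and $d_T$ induces the topology of $Y$.

\item[{\rm(2)}] $(M,d_t)$ converges to $(Y,d_T)$ in the Gromov-Hausdorff topology, and
$$\big|d_t(x,x')-d_T(\Phi(x),\Phi(x'))\big|\le C(T-t)^\alpha,\quad\forall x,x'\in M.$$

\item[{\rm(3)}] Every analytic subvariety $Z\subset Y$ has Hausdorff and Minkowski dimension $2\dim_{\mathbb C}Z$ with respect to $d_T$. In particular $Y\backslash Y^\circ$ has real codimension at least $2$.

\item[{\rm(4)}] If $m=n$, the convergence is smooth on $M^\circ$. The set $\mathcal R$ of points with tangent cone $\mathbb C^n$ equals $Y^\circ$ and is geodesically convex. The singular set $\mathcal S=Y\backslash\mathcal R$ is a subvariety of real codimension at least $4$ with respect to $d_T$.
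\end{itemize}
\end{theo}

Theorem \ref{main} contains Theorem \ref{old}. It proves the convergence statement and parts (1) and (2) of \cite[Conjecture 4.1]{LaTi} in full generality. Part (3) of that conjecture asks about smooth convergence on $M^\circ$, which we do not address when $m<n$. The proof rests on the following estimates, which hold across all singular fibres.

\begin{theo}\label{estimates}
Put $s=1-t/T$. There is $C$ such that for $\frac T2\le t<T$,
\begin{itemize}
\item[{\rm(1)}] $s^{C}\omega_0\le\omega_t\le s^{-C}\omega_0$ on $M$;
\item[{\rm(2)}] $\diam(M_y,d_t)\le C\sqrt{s\log(1/s)}$ for every $y\in Y$.
\end{itemize}
The order in {\rm(2)} is optimal. For a conic bundle on the del Pezzo surface of degree $7$, when $t$ is close to $T$, some fibre has diameter at least $C^{-1}\sqrt{s\log(1/s)}$, and the maximum of the scalar curvature is at least $C^{-1}s^{-1}\log(1/s)$.
\end{theo}

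\begin{rema}
In the collapsing projective case, Y. Zhang and Z. Zhang \cite{ZhZh} found the weak limit, and proved Gromov-Hausdorff convergence when $Y$ is smooth and there are no singular fibres. One-dimensional bases are treated in \cite{Zh}. For $T=\infty$ with $K_M$ semiample, and for collapsing Calabi-Yau metrics, the limit was identified by Song-Tian-Zhang \cite{SoTiZh} and Sz\'ekelyhidi \cite{Sz}. The latter also shows that the discriminant locus and the singular locus of the base have codimension at least $2$ and $4$. Those methods may well give the qualitative parts of Theorem \ref{main} (1) and (2). H\"older estimates for singular metrics are obtained through RCD theory in \cite{LeToZh,GuSoSt1,GuSoSt2}. To my knowledge the rate in Theorem \ref{main} (2), the formula in (3), and Theorem \ref{estimates} are new even under the hypotheses of Theorem \ref{old}.
\end{rema}

\begin{rema}
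For the K\"ahler-Ricci flow, Jian and Song \cite{JiSo1,JiSo2} have proved the Type I bounds $Cs^{-1}$ for the scalar curvature and $C\sqrt s$ for the fibre diameters. They deduce a polynomial bound for the metrics and convergence to a space homeomorphic to $Y$; see also \cite{LiZh} for the noncollapsing case. A Type I bound for \eqref{continuity} was anticipated in \cite[\S3.5]{LaTiZh}. Theorem \ref{estimates} shows that both Type I bounds fail for \eqref{continuity}, so the route of \cite{JiSo2} is not available here. The example is collapsing, and does not decide the Type I question when $m=n$.
\end{rema}

\section{A priori estimates for the continuity equation}

After replacing $\omega_t$ by $T^{-1}\omega_{Tt}$ we have $T=1$, although we keep the subscript $T$ for limit objects. Put
$$s=1-t,\qquad L=\log(1/s).$$
It is enough to consider $t\in[t_0,1)$ for a fixed $t_0$ as close to $1$ as we please. In particular $L\ge1$. The positive constants $C,c$ and exponents $\alpha,\gamma$ are independent of $t$ and may change from line to line. Functions and forms on $Y$ are identified with their pull-backs. We write $B_t(x,r)$ for the balls of $d_t$, and $\Delta_t=\tr_{\omega_t}\ddb$.

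By \eqref{contraction} there is a smooth volume form $\Omega$ of total mass $1$ with
\begin{equation}\label{Omega}
\Ric(\Omega)=\omega_0-\eta .
\end{equation}
Let $\eta_t=s\omega_0+t\eta$ and $V_t=\int_M\eta_t^n$, which is comparable to $s^{n-m}$. Then \eqref{continuity} becomes
\begin{equation}\label{MA}
\omega_t=\eta_t+\ddb u_t,\qquad \mu_t:=V_t^{-1}\omega_t^n=e^{u_t/t}\,\Omega .
\end{equation}
Note that $\Ric(\omega_t)\ge-2\omega_t$. The next two lemmas collect known facts.

\begin{lemm}\label{basic}
We have
$$|u_t|\le C,\quad \diam(M,d_t)\le C,\quad \eta\le C\omega_t,\quad \int_M|\nabla\eta|^2_{\omega_t}\,d\mu_t\le C.$$
In particular $c\,\Omega\le\mu_t\le C\Omega$ and $d_Y(\Phi(x),\Phi(x'))\le Cd_t(x,x')$.
\end{lemm}
\begin{proof}
Since $\eta_t^n\le CV_t\Omega$, the maximum principle gives $u_t\le C$. The probability measures $\mu_t$ therefore have bounded densities, and $\osc u_t\le C$ by the uniform $L^\infty$ estimate for degenerating classes \cite{DePa,GuPhTo}. As $u_t$ vanishes somewhere, $|u_t|\le C$. K\"ahler metrics in a bounded set of classes, with normalized volume forms uniformly comparable to $\Omega$, have bounded diameter \cite[Theorem 1.1]{GPSS}.

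Locally $\eta$ is induced by a K\"ahler metric on an open set of $\mathbb C^N$, so the Schwarz lemma \cite{Ya} gives $\Delta_t\log\tr_{\omega_t}\eta\ge-C-C\tr_{\omega_t}\eta$. Also $\Delta_tu_t\le n-t\tr_{\omega_t}\eta$. The maximum principle for $\log\tr_{\omega_t}\eta-Cu_t$ yields $\eta\le C\omega_t$. The Chern-Lu formula in the same local embeddings now gives
$$\Delta_t\tr_{\omega_t}\eta\ge|\nabla d\Phi|^2-C\ge c|\nabla\eta|^2-C,$$
and we integrate over $M$.
\end{proof}

\begin{lemm}\label{comparison}
The spaces $(M,d_t,\mu_t)$ satisfy uniform volume doubling and Poincar\'e inequalities on balls. Moreover, for $0<r\le1$:
\begin{itemize}
\item[{\rm(1)}] $\mu_t(B_t(x,r))\ge cr^{2n}$.
\item[{\rm(2)}] If $f\ge0$ is Lipschitz and $\Delta_tf\ge-Ar^{-2}f$ on $B_t(x,r)$, then $f(x)\le C(A)\fint_{B_t(x,r)}f\,d\mu_t$.
\item[{\rm(3)}] If $f\ge0$ is a Borel function on $M^\circ$ and $x,x'\in M$, there is a minimal $\omega_t$-geodesic $\Gamma\subset M^\circ$ from a point of $B_t(x,r)$ to a point of $B_t(x',r)$ with $\int_\Gamma f\le Cr^{-4n}\int f\,d\mu_t$.
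\end{itemize}
\end{lemm}
\begin{proof}
Given the Ricci and diameter bounds, these are the Bishop-Gromov theorem, the Poincar\'e and mean value inequalities \cite{Sa}, and the segment inequality \cite[Theorem 2.11]{ChCo}. For (3) we also use that almost every minimal geodesic from a point of $M^\circ$ stays in $M^\circ$. Indeed, the initial direction is a smooth function off the cut locus, and it sends the set $M\backslash M^\circ$, of real dimension at most $2n-2$, to a null subset of the unit sphere.
\end{proof}

For a function $f$ on $M$, let $\bar f=\Phi_*(f\mu_t)/\Phi_*\mu_t$. This is the orthogonal projection of $f$ in $L^2(\mu_t)$ to the functions pulled back from $Y$.

\begin{lemm}\label{poincare}
If every fibre has $d_t$-diameter at most $D\le1$, then
$$\int_M|f-\bar f|^2d\mu_t\le CD^2\int_M|\nabla f|^2_{\omega_t}d\mu_t .$$
\end{lemm}
\begin{proof}
Take a maximal $D$-separated set $\{x_j\}$. Let $Y_j$ consist of those $y$ for which $j$ is the first index with $d_t(x_j,M_y)\le D$. The $Y_j$ partition $Y$, and $\Phi^{-1}(Y_j)\subset B_t(x_j,3D)$. Compare $f$ with the function whose value on $Y_j$ is the average of $f$ over this ball. The balls have bounded overlap, so the Poincar\'e inequality gives the result.
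\end{proof}

\section{Partial $C^0$ estimate near a fibre}

\subsection{Preliminaries}

By a chart we mean an open set $U\subset Y$ with a closed embedding $z:U\to\{|z|<5\}\subset\mathbb C^N$, such that $\eta=\ddb\rho$ for a smooth strictly plurisubharmonic function $\rho$ on the ball. We identify $U$ with its image and put
$$X_a=\{x\in\Phi^{-1}(U)\,|\,|z(x)|<a\}.$$
Fix finitely many charts whose sets $X_{1/8}$ cover $M$, and work in one of them. Let
$$\varphi=\varphi_t=\frac{u_t+t\rho}{s},\qquad\mbox{so that}\quad\hat\omega:=\frac{\omega_t}{s}=\omega_0+\ddb\varphi .$$
Let $\mathcal F_t$ be the set of holomorphic functions $F$ on $X_2$ with $|F|^4\le e^{\varphi}$. They are constant on the fibres. Define
$$q_F=\varphi-\log|F|^4\in[0,\infty],\qquad Q_t(x)=\inf_{F\in\mathcal F_t}q_F(x).$$
Constant functions show that $Q_t\le\osc_{X_2}\varphi_t$, and the infimum is attained by Montel's theorem. Multiplying $F$ by constants gives $|Q_t-Q_{t'}|\le2\sup_{X_2}|\varphi_t-\varphi_{t'}|$, so $Q_t(x)$ is continuous in $t$. Lemma \ref{basic} only gives $Q_t\le C/s$. The aim of this section is the following.

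\begin{theo}\label{partial}
$Q_t\le CL$ on $X_{1/4}$.
\end{theo}

The K\"ahler manifold $X_3$ is weakly pseudoconvex, so the $L^2$ estimate of \cite{De82} applies in the following form. Let $E$ be a Hermitian line bundle with curvature form $\Theta_E$, let $\psi$ be quasi-plurisubharmonic, and suppose $\Theta_E+\Ric(\Omega)+\ddb\psi\ge\chi$ for a K\"ahler form $\chi$. Then for any $\bar\partial$-closed $E$-valued $(0,1)$-form $\xi$ we can solve $\bar\partial h=\xi$ with
\begin{equation}\label{L2}
\int_{X_3}|h|^2e^{-\psi}\Omega\le\int_{X_3}|\xi|_\chi^2e^{-\psi}\Omega,
\end{equation}
provided the right hand side is finite.

We also use globally subanalytic sets and functions, called definable for short; see \cite{DrMi}. We embed $M$ real analytically in a Euclidean space. The induced distance is Lipschitz equivalent to $d_0$, and replaces it whenever definability matters. Definability is preserved by Boolean operations, projections, closures, infima and suprema, and the following facts hold.
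\begin{itemize}
\item[(D1)] A definable set has a finite decomposition into analytic cells, on each of which a given definable function is continuous. The nonempty fibres of a cell, under projection to an initial block of coordinates, are connected real analytic manifolds. A nonempty definable set $D$ satisfies $\dim(\overline D\backslash D)<\dim D=\dim\overline D$.
\item[(D2)] A positive definable function of $\epsilon>0$ is bounded below by a power of $\epsilon$ near $0$. If $f,g$ are continuous definable functions on a compact set and $f^{-1}(0)\subset g^{-1}(0)$, then $|g|\le C|f|^\gamma$ (the {\L}ojasiewicz inequality).
\item[(D3)] The finite members of a definable family have bounded cardinality. By Crofton's formula, the members of a bounded definable family of sets of dimension at most $k$ therefore have bounded $k$-dimensional measure.
\end{itemize}

The set $M\times_YM$ is locally defined by $z(x)=z(x')$, so the {\L}ojasiewicz inequality gives the following.

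\begin{lemm}\label{pairs}
There is $\beta>0$ such that for any $x,x'\in M$ one can find $x_1,x_1'$ in a common fibre with
$$d_0(x,x_1)+d_0(x',x_1')\le Cd_Y(\Phi(x),\Phi(x'))^\beta.$$
\end{lemm}

\subsection{Gradient estimate for holomorphic functions}

The next lemma is a weighted form of the usual gradient estimate for holomorphic sections; compare \cite[\S3.5]{LaTiZh}. The weight takes the place of a Type I bound.

\begin{lemm}\label{gradient}
There is $A$ such that for any $F\in\mathcal F_t$, with $q=q_F$:
\begin{itemize}
\item[{\rm(1)}] $e^{-A(q+L)}\omega_0\le\omega_t\le e^{A(q+L)}\omega_0$ on $X_1$;
\item[{\rm(2)}] if $x\in X_1$, $K\ge L$ and $q(x)\le K$, then $q\le K+1$ on $B_0(x,e^{-AK})$.
\end{itemize}
\end{lemm}
\begin{proof}
We compute with $\hat\omega$, whose Ricci form is at least $-\hat\omega$. Put $S=\tr_{\hat\omega}\omega_0$ and $P=|\partial q|^2$. Where $F\neq0$ we have $\ddb q=\hat\omega-\omega_0$ and $\Delta q=n-S$. The Schwarz lemma gives $\Delta\log S\ge-1-C_0S$. Fix an integer $k\ge C_0+1$. Then $\tilde S=e^{-kq}S$ is smooth, $\tilde S\le S$, and
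\begin{equation}\label{schwarz}
\Delta\log\tilde S\ge S-C\quad\mbox{where }F\ne0.
\end{equation}
The function $(4-|z|^2)^2\tilde S$ tends to $0$ at the boundary of $X_2$. At a positive maximum, \eqref{schwarz} and $\eta\le C\hat\omega$ give $S\le C(4-|z|^2)^{-2}$. Hence $\tilde S\le C$ on $X_{3/2}$. Together with $\omega_t^n\le C\omega_0^n$ this gives
\begin{equation}\label{twosided}
ce^{-kq}\omega_0\le\hat\omega\le Cs^{-n}e^{nkq}\omega_0\quad\mbox{on }X_{3/2},
\end{equation}
which proves (1).

Let $l=k+1$. In a unitary frame the Bochner formula reads
\begin{align*}
e^{lq}\Delta(e^{-lq}P)={}&\sum|q_{ij}-lq_iq_j|^2+\sum|q_{i\bar j}|^2-2\re\sum S_iq_{\bar i}\\
&+\sum(R_{i\bar j}-2lq_{i\bar j})q_{\bar i}q_j-lP(n-S)\\
\ge{}&-CP-2|\partial S|\sqrt P,
\end{align*}
where we used $\ddb q\le\hat\omega$. On $X_{3/2}$ we have
$$2e^{-lq}|\partial S|\sqrt P\le2e^{-q}\tilde S\big(|\partial\log\tilde S|+k\sqrt P\big)\sqrt P\le\tilde S|\partial\log\tilde S|^2+Ce^{-q}P.$$
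Moreover $\Delta\tilde S\ge\tilde S|\partial\log\tilde S|^2-C$ by \eqref{schwarz}, and $\Delta e^{-q}\ge e^{-q}P-n$. So for a large constant $C_1$,
$$G=e^{-lq}P+\tilde S+C_1e^{-q}\qquad\mbox{satisfies}\qquad\Delta G\ge-C .$$
The function $f=e^{-q/2}=|F|^2e^{-\varphi/2}$ is smooth and $e^{-q}P=4|\partial f|^2$. Thus $G$ is smooth, and the inequality holds on all of $X_{3/2}$.

For $x\in X_{5/4}$, the $\hat\omega$-ball of radius $2$ about $x$ lies in $X_{3/2}$, by Lemma \ref{basic}. Since $0\le f\le1$ and $\Delta f\ge-n/2$, integration by parts with a cut-off and volume doubling bound the average of $|\partial f|^2$ over the ball of radius $1$. Lemma \ref{comparison} (2), applied to $G+1$ with $r=\sqrt s$, gives $G(x)\le C$. Thus $P\le Ce^{lq}$ on $X_{5/4}$. By \eqref{twosided}, the function $e^{-jq}$ with $j=nk+l$ has $\omega_0$-gradient at most $Cs^{-n}$ there. In the situation of (2), for large $A$ we get
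$$e^{-jq}\ge e^{-jK}-Ce^{(n-A)K}\ge e^{-j(K+1)}\quad\mbox{on }B_0(x,e^{-AK}).\qedhere$$
\end{proof}

\subsection{Harnack inequality along the fibres}

We next show that a bound for $q_F$ at one point propagates to the whole fibre and to all nearby fibres. The first step is a construction from Demailly's regularization theorem \cite{De92}. We give the powers of $K_M^{-1}$ the metrics induced by $\Omega$.

\begin{lemm}\label{section}
There is an integer $p\ge1$ such that for all $t$ and $x'\in X_2$ there is $\sigma\in H^0(X_3,K_M^{-p})$ with
$$|\sigma(x')|=1,\qquad\int_{X_3}|\sigma|^2e^{-\varphi}\Omega\le Ce^{-\varphi(x')}.$$
\end{lemm}
\begin{proof}
Take a coordinate ball in $X_3$ of fixed size, with coordinates $w$ centered at $x'$. Since $\varphi+C|w|^2$ is plurisubharmonic, the Ohsawa-Takegoshi theorem \cite{OhTa} gives a section $\sigma'$ with the two properties on this ball. Let $\zeta$ be a fixed cut-off on the ball, equal to $1$ near $x'$, and put $\psi=\varphi+(p+1)\rho+n\zeta\log|w|^2$. By \eqref{Omega},
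$$(p+1)\Ric(\Omega)+\ddb\psi\ge(p-C)\omega_0\ge\omega_0$$
for large $p$. Solve $\bar\partial h=\bar\partial(\zeta\sigma')$ by \eqref{L2}. The pole of $\psi$ forces $h(x')=0$, and we take $\sigma=\zeta\sigma'-h$.
\end{proof}

The sheaf $\Phi_*K_M^{-p}$ is coherent and $U$ is Stein. So there is a finite dimensional space $\mathcal H$ of sections over $\Phi^{-1}(U)$ which generates this sheaf over $\{|z|\le2\}$. On each fibre in $X_2$, a section from Lemma \ref{section} agrees with an element of $\mathcal H$. In particular a basis $\{\sigma_i\}$ of $\mathcal H$ has no common zero in $X_2$. We use the convention $\dist(y,\emptyset)=1$.

\begin{lemm}\label{remez}
There are compact definable sets $U\cap\{|z|\le\frac34\}=Z_0\supset Z_1\supset\dots\supset Z_k=\emptyset$ and an integer $N_0$ with the following property. For $y\in Z_j\backslash Z_{j+1}$, the fibre $M_y$ is a union of at most $N_0$ compact sets $\Sigma$, each satisfying
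$$\sup_{\Sigma\cap B_0(x,\delta)}|\sigma|\ge c\big(\delta\dist(y,Z_{j+1})\big)^{N_0}\sup_\Sigma|\sigma|,\quad\forall\sigma\in\mathcal H,\ x\in\Sigma,\ 0<\delta\le1.$$
\end{lemm}
\begin{proof}
We may use Euclidean balls $B(x,\delta)$ and the equivalent real analytic norm $\|\sigma\|^2=|\sigma|^2/\sum|\sigma_i|^2$. Decompose $\{(y,x)\,|\,y\in Z_0,\ x\in M_y\}$ into analytic cells. Let the sets $\Sigma$ be the closures of the nonempty fibres of these cells over $y$. Put
$$\theta(y,\delta)=\inf\Big\{\sup_{\Sigma\cap B(x,\delta)}\|\sigma\|\ \Big|\ x\in\Sigma\subset M_y,\ \sigma\in\mathcal H,\ \sup_\Sigma\|\sigma\|=1\Big\}.$$
This function is definable and nondecreasing in $\delta$. It is also positive. Otherwise, by compactness of $\Sigma$ and of the unit sphere of $\mathcal H|_\Sigma$, some $\sigma$ with $\sup_\Sigma\|\sigma\|=1$ would vanish on a nonempty open subset of $\Sigma$. This is impossible, since $\Sigma$ is the closure of a connected analytic manifold.

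Suppose $Z_j\neq\emptyset$ is given. Decompose $Z_j\times(0,1]$ into cells on which $\theta$ is continuous. This partitions $Z_j$ into cells $D$, and the lowest cell over $D$ has the form $\{0<\delta<\delta_D(y)\}$ with $\delta_D$ continuous and positive. Let $Z_{j+1}$ be the closure of $\bigcup(\overline D\backslash D)$. It has smaller dimension than $Z_j$, so the construction terminates. Each $D\backslash Z_{j+1}$ is closed in $Z_j\backslash Z_{j+1}$, and hence also open. By monotonicity in $\delta$, the function $\theta$ is locally bounded away from zero on $(Z_j\backslash Z_{j+1})\times(0,1]$. Therefore
$$\inf\{\theta(y,\epsilon)\,|\,y\in Z_j,\ \dist(y,Z_{j+1})\ge\epsilon\}$$
is a positive nondecreasing definable function of small $\epsilon$. By (D2) it is bounded below by a power of $\epsilon$, and the lemma follows.
\end{proof}

\begin{prop}\label{harnack}
There is $H\ge1$ such that for any $F\in\mathcal F_t$, $K\ge L$ and $x,x'\in X_{1/2}$,
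$$q_F(x)\le K\ \mbox{ and }\ |z(x)-z(x')|\le e^{-HK}\quad\Longrightarrow\quad q_F(x')\le HK.$$
\end{prop}
\begin{proof}
Write $q=q_F$ and assume $q(x)\le K$ throughout.

\medskip\noindent
Step 1: if $x,x'\in M_y$ and $y\in Z_j\backslash Z_{j+1}$, then
\begin{equation}\label{weakharnack}
q(x')\le C\big(K+|\log\dist(y,Z_{j+1})|\big).
\end{equation}
Since $M_y$ is connected, $x$ and $x'$ are linked by a chain of at most $N_0$ of the sets $\Sigma$. So it suffices to treat $x,x'\in\Sigma$. Let $\delta=e^{-AK}$. By Lemma \ref{gradient}, $q\le K+1$ on $B_0(x,\delta)$, so $F$ has no zero there. Take $\sigma$ from Lemma \ref{section} for the point $x'$. The section $\tilde\sigma=F(y)^2F^{-2}\sigma$ is holomorphic on this ball, agrees there with $\sigma$ along $M_y$, and satisfies
$$\int_{B_0(x,\delta)}|\tilde\sigma|^2\Omega=|F(y)|^4\int_{B_0(x,\delta)}|\sigma|^2e^{q-\varphi}\Omega\le Ce^{K-q(x')}.$$
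Lemma \ref{remez} and the Euclidean mean value inequality give
$$c\big(\delta\dist(y,Z_{j+1})\big)^{2N_0}\le\sup_{\Sigma\cap B_0(x,\delta/2)}|\sigma|^2\le C\delta^{-2n}e^{K-q(x')},$$
which is \eqref{weakharnack}.

\medskip\noindent
Step 2: there is $H_j\ge1$ such that $q(x')\le H_jK$ whenever $x,x'\in M_y$ and $y\in Z_j$.

We use descending induction on $j$. If $Z_{j+1}=\emptyset$, this is Step 1. Otherwise apply the {\L}ojasiewicz inequality on the compact set of pairs lying in a common fibre over $Z_j$. It gives $x_1,x_1'$ in a common fibre over $Z_{j+1}$ with
$$d_0(x,x_1)+d_0(x',x_1')\le C\dist(y,Z_{j+1})^\gamma.$$
Choose a constant $B$ so large that the right hand side is less than $e^{-2AH_{j+1}K}$ whenever $\dist(y,Z_{j+1})\le e^{-BK}$. In that case Lemma \ref{gradient} gives $q(x_1)\le2K$, the induction hypothesis gives $q(x_1')\le2H_{j+1}K$, and Lemma \ref{gradient} again gives $q(x')\le2H_{j+1}K+1$. If $\dist(y,Z_{j+1})>e^{-BK}$, we use \eqref{weakharnack}.

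\medskip\noindent
Step 3: the general case.

For large $H$, Lemma \ref{pairs} gives $x_1,x_1'$ in a common fibre over $Z_0$, at distance less than $e^{-2AH_0K}$ from $x,x'$ respectively. As in Step 2 we get $q(x')\le2H_0K+1\le HK$.
\end{proof}

\subsection{Proof of the partial $C^0$ estimate}

Fix $x\in X_{1/4}$ and put $y=z(x)$. For small $\delta$ define $W(\delta)\subset M$ and $a(\delta)$ by
$$W(\delta)=\{|z-y|<\delta\},\qquad\int_{W(\delta)}\Omega=\delta^{a(\delta)}.$$
The function $a$ does not depend on $t$. Since $W(\delta)\supset B_0(x,c\delta)$, we have $0\le a(\delta)\le2n+1$ for small $\delta$, uniformly in $x$. With $H$ from Proposition \ref{harnack} and $\beta$ from Lemma \ref{pairs}, put
$$\epsilon=\frac1{12H^2},\qquad\Lambda=\max\Big\{\frac2\epsilon,\frac{n+3}\beta\Big\}.$$
The key point is that $Q_t(x)$ must avoid the large values corresponding to scales at which $a$ hardly increases.

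\begin{lemm}\label{gap}
There is $C_*$, independent of $x$ and $t$, with the following property. If $K\ge C_*L$ and $\delta=e^{-HK}$ satisfies $a(\delta^\Lambda)\le a(\delta)+\frac\epsilon2$, then $Q_t(x)\neq K$.
\end{lemm}
\begin{proof}
Suppose $Q_t(x)=q_F(x)=K$, and write $q=q_F$. We will construct a better function than $F$. Taking $C_*$ large makes $\delta$ smaller than any given power of $s$.

Proposition \ref{harnack} gives $q\le HK$ on $W(\delta)$. It also gives $q\ge K/(2H)$ there if $C_*\ge2H$, since otherwise we would have $q(x)\le K/2$. Thus
\begin{equation}\label{pinch}
\delta^{1/2}\le|F|^2e^{-\varphi/2}\le\delta^{3\epsilon}\quad\mbox{on }W(\delta).
\end{equation}
Let $b=a(\delta)+\epsilon$, and put
$$\varpi=\big(|z-y|^2+\delta^{2\Lambda}\big)^{-b/2},\quad\psi_1=\frac{\log(|z-y|^2+\delta^2)}{|\log\delta|},\quad\psi=\frac\varphi2+\rho-\log\varpi+\psi_1.$$
On $X_3$ we have $|\psi_1|\le C$ and $\varpi\ge c$. By \eqref{Omega},
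$$\Ric(\Omega)+\ddb\psi\ge\chi:=\tfrac12\omega_0+\ddb\psi_1.$$
Let $\zeta$ be a standard cut-off function of $|z-y|/\delta$, supported in $W(\delta)$ and equal to $1$ on $W(\delta/2)$. Then $|\bar\partial\zeta|_\chi^2\le C|\log\delta|$. By \eqref{L2} and \eqref{pinch} there is $h$ with $\bar\partial h=F\bar\partial\zeta$ and
\begin{equation}\label{correction}
\int_{X_3}|h|^2e^{-\varphi/2}\varpi\,\Omega\le C|\log\delta|\,\delta^{3\epsilon-b+a(\delta)}\le\delta^\epsilon.
\end{equation}

We claim that $|h(x)|\le\frac12|F(x)|$. The function $g=h/F$ is holomorphic on $W(\delta/2)$, and by \eqref{pinch} and \eqref{correction},
\begin{equation}\label{gbound}
\int_{W(\delta/2)}|g|^2\varpi\,\Omega\le\delta^{-1/2}.
\end{equation}
The Cauchy estimates on $\omega_0$-balls of radius $c\delta$ give $|\nabla g|_{\omega_0}\le C\delta^{-n-2}$ on $W(\delta/4)$. For $x'\in W(\delta^\Lambda)$, Lemma \ref{pairs} moves $x$ and $x'$ into a common fibre along paths of length at most $C\delta^{n+3}$. These paths stay in $W(\delta/4)$, and $g$ is constant on the fibre. So $|g(x)-g(x')|\le C\delta$. On the other hand, \eqref{gbound} and the hypothesis on $a$ give
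$$\fint_{W(\delta^\Lambda)}|g|^2\Omega\le C\delta^{\Lambda(b-a(\delta^\Lambda))-1/2}\le C\delta^{\Lambda\epsilon/2-1/2}\le C\delta^{1/2}.$$
Hence $|g(x)|\le C\delta^{1/4}\le\frac12$, as claimed.

The function $F_1=\zeta F-h$ is holomorphic on $X_3$, and $|F_1(x)|\ge\frac12|F(x)|$. Let $f=|F_1|^2e^{-\varphi/2}$. Then $\int_{X_3}f\,\Omega\le C\delta^\epsilon$ by \eqref{pinch} and \eqref{correction}, and $\Delta_tf\ge-\frac n{2s}f$. Lemma \ref{comparison} with $r=\sqrt s$ gives
$$\sup_{X_2}f\le Cs^{-n}\delta^\epsilon\le\tfrac19$$
for large $C_*$. So $3F_1\in\mathcal F_t$ and $|3F_1(x)|>|F(x)|$, contradicting the choice of $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{partial}]
Increase $C_*$ so that $Q_{t_0}<C_*$. Fix $x\in X_{1/4}$ and $t_1\in[t_0,1)$, and put
$$K_j=C_*\Lambda^j\log\frac1{1-t_1},\qquad\delta_j=e^{-HK_j},\qquad j\ge0.$$
Then $\delta_{j+1}=\delta_j^\Lambda$. Since $0\le a\le2n+1$, some $j\le2(2n+1)/\epsilon$ satisfies $a(\delta_{j+1})\le a(\delta_j)+\frac\epsilon2$. By Lemma \ref{gap}, $Q_t(x)\ne K_j$ for all $t\in[t_0,t_1]$. As $Q_t(x)$ is continuous in $t$ and $Q_{t_0}(x)<K_j$, we conclude that $Q_{t_1}(x)<K_j$.
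\end{proof}

Theorem \ref{partial} and Lemma \ref{gradient} (1) give Theorem \ref{estimates} (1):
\begin{equation}\label{polynomial}
s^C\omega_0\le\omega_t\le s^{-C}\omega_0.
\end{equation}
A second consequence is that $u_t$ is close to a potential in the limit class.

\begin{coro}\label{approx}
There is $v_t\in C^\infty(M)$ with $\eta+\ddb v_t\ge0$ and $|u_t-v_t|\le CsL$.
\end{coro}
\begin{proof}
We use Richberg's gluing. For $x\in M$, choose a chart with $x\in X_{1/8}$ and $F\in\mathcal F_t$ with $q_F(x)\le C_2L$, where $C_2$ is the constant of Theorem \ref{partial}. Put $\tau=4C_2sL$. On $X_2$ consider
$$f=u_t-sq_F-\tau|z|^2=s\log|F|^4-t\rho-\tau|z|^2.$$
It satisfies $\ddb f\ge-(1+C\tau)\eta$ and $f\le u_t$. Moreover $f>u_t-\tau/2$ in a neighborhood of $x$, while $f\le u_t-\tau$ outside $X_1$. Cover $M$ by finitely many such neighborhoods, and take the regularized maximum, with parameter $\tau/8$, of the corresponding functions. No function contributes near its poles or outside its set $X_1$. The result is therefore a smooth $(1+C\tau)\eta$-plurisubharmonic function on $M$ within $\tau$ of $u_t$. Divide it by $1+C\tau$.
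\end{proof}

\section{Metric structure of the limit space}

\subsection{Diameter bound for the fibres}

We need a version of the Chern-Levine-Nirenberg inequality on metric balls.

\begin{lemm}\label{mass}
Let $\Theta$ be a closed positive current of bidimension $(k,k)$ on $M$, and $\chi\ge0$ a smooth closed $(1,1)$-form. Let $h$ be a smooth function on $B_t(x,r)$ with $\chi+\ddb h\ge0$ and $\osc h\le D$. Then
$$\int_{B_t(x,r/2)}(\chi+\ddb h)^k\wedge\Theta\le C(k)\int_{B_t(x,r)}(\chi+Dr^{-2}\omega_t)^k\wedge\Theta.$$
\end{lemm}
\begin{proof}
Assume $0\le h\le D$ and put $f=2D-h$. Let $\Xi$ be a closed positive current of bidimension $(1,1)$ on the ball, and $g$ a real test function. Integrating by parts and completing a square,
\begin{align*}
\int\frac{g^2}f\ddb h\wedge\Xi&=-\re\int\ii\Big(\frac{2g}f\partial g+\frac{g^2}{f^2}\partial h\Big)\wedge\bar\partial h\wedge\Xi\\
&\le\int\ii\partial g\wedge\bar\partial g\wedge\Xi.
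\end{align*}
Since $D\le f\le2D$, it follows that
$$\int g^2(\chi+\ddb h)\wedge\Xi\le2\int\big(g^2\chi+D\ii\partial g\wedge\bar\partial g\big)\wedge\Xi.$$
Let $\zeta$ be a cut-off on $B_t(x,r)$, equal to $1$ on $B_t(x,r/2)$, with $|\nabla\zeta|\le4/r$. Apply the last inequality for $j=k,\dots,1$ with $g=\zeta^j$ and $\Xi=(\chi+\ddb h)^{j-1}\wedge(\chi+Dr^{-2}\omega_t)^{k-j}\wedge\Theta$.
\end{proof}

\begin{prop}\label{fibre}
$\diam(M_y,d_t)\le C\sqrt{sL}$ for all $y\in Y$.
\end{prop}
\begin{proof}
For $k\ge1$ let $\Sigma$ be the union of the $k$-dimensional irreducible components of $M_y$. Up to a null set, it is the set where $M_y$ has local real dimension $2k$. These sets form a definable family in each chart, so $\int_\Sigma\omega_0^k\le C$ by (D3). As $\eta$ vanishes on $\Sigma$,
\begin{equation}\label{total}
\int_\Sigma(\omega_0+s^{-1}\omega_t)^k=2^k\int_\Sigma\omega_0^k\le C.
\end{equation}
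Let $r=\sqrt{sL}$ and $x\in\Sigma$. Take coordinates $w$ centered at $x$ and a cut-off $\zeta$, both of fixed size. By \eqref{polynomial} there is $\delta=s^C$ with $\{|w|<\delta\}\subset B_t(x,r/2)$. The function $h=\zeta\log(|w|^2+\delta^2)$ satisfies $\osc h\le CL$ and $\ddb h\ge-C\omega_0$ on $M$, and $\ddb h\ge c\delta^{-2}\omega_0$ on $\{|w|<\delta\}$. By Lelong's inequality, $\Sigma\cap\{|w|<\delta\}$ has $\omega_0$-volume at least $c\delta^{2k}$. Lemma \ref{mass} with $\Theta=[\Sigma]$ and $\chi=C\omega_0$ now gives
$$\int_{\Sigma\cap B_t(x,r)}(\omega_0+s^{-1}\omega_t)^k\ge c.$$
By \eqref{total}, a $2r$-separated subset of $M_y$ has a bounded number of points. Since $M_y$ is connected, its diameter is at most $Cr$.
\end{proof}

This proves Theorem \ref{estimates} (2). It also proves Theorem \ref{main} when $Y$ is a point, so we assume $m\ge1$ from now on.

\subsection{Convergence of the potentials}

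\begin{prop}\label{potential}
There is a continuous function $u_T$ on $Y$, which is $\eta$-plurisubharmonic on $M$, such that $|u_t-u_T|\le Cs^\gamma$.
\end{prop}
\begin{proof}
Let $v$ be smooth with $\eta_v=\eta+\ddb v\ge0$. The mass of $\eta_v^j\wedge\omega_0^{n-j}$ does not depend on $v$, and vanishes for $j>m$. So, in total variation and uniformly in $v$,
\begin{equation}\label{expansion}
V_t^{-1}(s\omega_0+t\eta_v)^n=\nu_v+O(s),\qquad\nu_v=\frac{\eta_v^m\wedge\omega_0^{n-m}}{\int_M\eta^m\wedge\omega_0^{n-m}}.
\end{equation}
We use the Monge-Amp\`ere energy, as in the variational method of \cite{BBGZ}:
$$E_t(\phi)=V_t^{-1}\int_0^1\!\int_M\phi\,(\eta_t+\tau\ddb\phi)^n\,d\tau .$$
On $\eta_t$-plurisubharmonic functions it is concave, with derivative the probability measure $V_t^{-1}(\eta_t+\ddb\phi)^n$. In particular it is $1$-Lipschitz for the supremum norm. By \eqref{expansion}, $E_t(tv)=E(v)+O(s\sup|v|)$, where $E(v)=\int_0^1\int_Mv\,d\nu_{\tau v}\,d\tau$ is independent of $t$.

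Let $t\le t'<1$. Corollary \ref{approx} and concavity give
$$E(v_{t'})-E(v_t)\le E_t(tv_{t'})-E_t(u_t)+CsL\le\int_M(u_{t'}-u_t)\,d\mu_t+CsL.$$
The same holds with $t$ and $t'$ exchanged, with the same error. Adding the two, we get $\int(u_{t'}-u_t)(d\mu_{t'}-d\mu_t)\le CsL$. Both $\mu_t-e^{u_t}\Omega$ and $\mu_{t'}-e^{u_{t'}}\Omega$ are $O(s)\Omega$, so
$$\int_M|u_{t'}-u_t|^2\,\Omega\le CsL.$$
Next, $\Delta_t(tv_{t'}-u_t)\ge-n$. Lemma \ref{comparison}, applied to $(tv_{t'}-u_t)_++r^2$, gives
$$\sup_M(u_{t'}-u_t)\le C\big(r^2+r^{-n}\sqrt{sL}\big).$$
Using $t'v_t-u_{t'}$ and $\Delta_{t'}$ we get the same bound for $u_t-u_{t'}$. With $r=s^{1/(4n)}$ this proves uniform convergence at the stated rate. The limit is also the uniform limit of the $v_t$. These are $\eta$-plurisubharmonic, and hence constant on the fibres.
\end{proof}

The next proof interpolates between a rate of convergence and a polynomial bound, as Jian and Song do for the flow in \cite[\S3]{JiSo2}. It then passes from potentials to distances by the argument of Y. Li \cite[Theorem 4.1]{Li}.

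\begin{prop}\label{holder}
The function $u_T$ is H\"older continuous on $Y$. Moreover $d_t\le Cd_0^\alpha$, and for $x\in M_y$, $x'\in M_{y'}$,
\begin{equation}\label{holderdistance}
c\,d_Y(y,y')\le d_t(x,x')\le C\big(d_Y(y,y')^\alpha+\sqrt{sL}\big).
\end{equation}
\end{prop}
\begin{proof}
By \eqref{polynomial} and elliptic estimates for $\omega_0$, we have $|\nabla u_t|_{\omega_0}\le s^{-C_3}$. Let $\delta=d_0(x,x')$ be small, and define $t_1\le t$ by $1-t_1=\max\{s,\delta^{1/(2C_3)}\}$. Either $t_1=t$, or Proposition \ref{potential} bounds $|u_t-u_{t_1}|$ by a power of $\delta$. So
$$|u_t(x)-u_t(x')|\le2\sup|u_t-u_{t_1}|+\delta^{1/2}\le C\delta^\gamma .$$
Thus the $u_t$ are uniformly H\"older continuous on $M$, and $u_T$ is H\"older continuous on $Y$ by Lemma \ref{pairs}.

Let $f=d_t(x_0,\cdot)$, so that $|\nabla f|^2_{\omega_0}\le C\tr_{\omega_0}\omega_t$. Integrating by parts against a cut-off $\zeta$ at scale $\delta$,
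$$\int_{B_0(x,\delta)}|\nabla f|_{\omega_0}^2\,\omega_0^n\le C\int_M\big(\zeta\eta_t+(u_t-u_t(x))\ddb\zeta\big)\wedge\omega_0^{n-1}\le C\delta^{2n-2+\gamma}.$$
Morrey's lemma gives $d_t\le Cd_0^{\gamma/2}$. The upper bound in \eqref{holderdistance} then follows from Lemma \ref{pairs} and Proposition \ref{fibre}. The lower bound is in Lemma \ref{basic}.
\end{proof}

\begin{lemm}\label{limitequation}
The current $\omega_T=\eta+\ddb u_T$ is a smooth K\"ahler metric on $Y^\circ$. With $V=\int_Y\eta^m$, it satisfies
\begin{equation}\label{limitMA}
\omega_T^m=Ve^{u_T}\Phi_*\Omega\quad\mbox{on }Y^\circ.
\end{equation}
\end{lemm}
\begin{proof}
Let $f\in C_0^\infty(Y^\circ)$, so that $\pm\ddb f\le C_f\eta$. Integration by parts and Corollary \ref{approx} give
$$\Big|\int_Mf\big(\omega_t^n-(s\omega_0+t\eta_{v_t})^n\big)\Big|\le CC_f\,sL\int_M\eta\wedge\eta_t^{n-1}\le CC_f\,sL\,V_t.$$
By \eqref{expansion}, $\int_Mfe^{u_T}\Omega=\lim\int_Mf\,d\nu_{v_t}=V^{-1}\lim\int_Yf\eta_{v_t}^m$. Since $v_t\to u_T$ uniformly, \eqref{limitMA} holds in the Bedford-Taylor sense. Its right hand side is positive and locally H\"older continuous. Lemma \ref{basic} gives $\omega_T\ge c\eta$, hence $\omega_T\wedge\eta^{m-1}\le C\omega_T^m$. So $u_T$ has locally bounded Laplacian on $Y^\circ$. Such a solution is locally $C^{2,\gamma}$ by \cite{Wa}, and then smooth by the Schauder estimates.
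\end{proof}

\subsection{Convergence of the metric tensors}

On $M^\circ$ let $\lambda_1\le\dots\le\lambda_m$ be the nonzero eigenvalues of $\Phi^*\omega_T$ with respect to $\omega_t$. Let $e_0=1,e_1,\dots,e_m$ be their elementary symmetric functions. As in Tosatti-Weinkove-Yang \cite{ToWeYa}, we control the eigenvalues through their sum and their product. Here we do so in an integral sense.

\begin{prop}\label{tensor}
There are $\gamma>0$ and Borel sets $\mathcal B_t\subset M^\circ$ such that
$$|\lambda_i-1|\le Cs^\gamma\ \mbox{ on }M^\circ\backslash\mathcal B_t,\qquad\int_{\mathcal B_t}e_j\,d\mu_t\le Cs^\gamma\ \mbox{ for }0\le j\le m.$$
\end{prop}
\begin{proof}
For fixed $s$, the integral $\int_M(s\omega_0+\tau\eta)^n$ is a polynomial in $\tau$ of degree $m$ with nonnegative coefficients. Since $u_T$ is bounded, differentiating $j$ times at $\tau=t$ gives
\begin{equation}\label{cohomology}
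\int_{M^\circ}e_j\,d\mu_t\le\binom njV_t^{-1}\int_M\eta^j\wedge\eta_t^{n-j}\le\binom mjt^{-j}.
\end{equation}
Write $e_m=J/J_T$, where
$$J=\binom nm\frac{\eta^m\wedge\omega_t^{n-m}}{\omega_t^n},\qquad J_T=\frac{\eta^m}{\omega_T^m}.$$
The function $J$ is the $m$-th symmetric function of the eigenvalues of $\eta$, which are bounded. So $|\nabla J|\le C|\nabla\eta|$. By Lemmas \ref{basic} and \ref{poincare} and Proposition \ref{fibre},
$$\int_M|J-\bar J|^2d\mu_t\le CsL.$$
Integration along the fibres gives $\Phi_*(J\mu_t)=(1+O(s))V^{-1}\eta^m$. Proposition \ref{potential} and \eqref{limitMA} give $\Phi_*\mu_t=(1+O(s^\gamma))V^{-1}\omega_T^m$. Hence $\bar J=(1+O(s^\gamma))J_T$.

By \eqref{limitMA}, $J_T$ is comparable to the fibre average, with respect to $\Omega$, of $J_0=\eta^m\wedge\omega_0^{n-m}/\Omega$. Locally $J_0$ is comparable to a nonzero sum of squared moduli of holomorphic functions. So Jensen's inequality gives $\int J_T^{-\gamma}\Omega\le C\int J_0^{-\gamma}\Omega<\infty$ for small $\gamma$.

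By Chebyshev's inequality, outside a set of measure $Cs^\gamma$ we have $|J-\bar J|\le s^{1/4}$ and $J_T\ge s^{1/8}$, and therefore $|e_m-1|\le Cs^\gamma$. The arithmetic-geometric mean inequality and \eqref{cohomology} then give
$$\int\big(\sqrt{\lambda_m}-\sqrt{\lambda_1}\big)^2d\mu_t\le\int\big(e_1-me_m^{1/m}\big)d\mu_t\le Cs^\gamma.$$
After decreasing $\gamma$, we get $|\lambda_i-1|\le Cs^\gamma$ outside a set $\mathcal B_t$ of measure $Cs^\gamma$. The integral of $e_j$ over the complement of $\mathcal B_t$ is thus at least $\binom mj-Cs^\gamma$. Subtract this from \eqref{cohomology}.
\end{proof}

\subsection{Gromov-Hausdorff convergence}

For $y\in Y^\circ$ put
$$\kappa_t(y)=\fint_{M_y}\lambda_1^{-1/2}\,\omega_t^{n-m}.$$

\begin{lemm}\label{lift}
We have $\int_{Y^\circ}(\kappa_t-1)_+^2\,\omega_T^m\le Cs^\gamma$. If $\Gamma$ is a smooth path in $Y^\circ$ from $\Phi(x)$ to $\Phi(x')$, with $\omega_T$-arclength $dl_T$, then
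$$d_t(x,x')\le\int_\Gamma\kappa_t\,dl_T+C\sqrt{sL}.$$
\end{lemm}
\begin{proof}
We have $e_m\mu_t=\binom nmV_t^{-1}\omega_T^m\wedge\omega_t^{n-m}$, and the volume of a smooth fibre is comparable to $V_t$. By Jensen's inequality the first integral is at most $C\int(\lambda_1^{-1/2}-1)_+^2e_m\,d\mu_t$. Since $e_m/\lambda_1\le e_{m-1}$, Proposition \ref{tensor} bounds this by $Cs^\gamma$.

Lift $\Gamma$ orthogonally to the fibres with respect to $\omega_t$. A lift has length at most $\int\lambda_1^{-1/2}dl_T$. Because $\omega_t$ is closed, the resulting parallel transport preserves the forms $\omega_t|_{M_y}$. So the average length of the lifts is at most $\int_\Gamma\kappa_t\,dl_T$. Choose a lift no longer than the average, and join its ends to $x$ and $x'$ by Proposition \ref{fibre}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1) and (2)]
By Proposition \ref{holder}, some sequence $d_{t_i}$ with $t_i\to1$ converges uniformly on $M\times M$. By \eqref{holderdistance} the limit is the pull-back of a distance $d_T$ on $Y$ with $c\,d_Y\le d_T\le Cd_Y^\alpha$. Let $d^\circ$ be the length distance of $(Y^\circ,\omega_T)$. Fix $\gamma$ valid in Proposition \ref{tensor} and Lemma \ref{lift}, and put $r=s^{\gamma/(8n+2)}$, so that $r^{-4n}s^{\gamma/2}=r$.

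\medskip\noindent
Step 1: $d_T\le d^\circ$ on $Y^\circ$.

It suffices to show that the ends of a smooth path $\Gamma$ in a coordinate ball of $Y^\circ$ have $d_T$-distance at most its length. Average the second inequality of Lemma \ref{lift} over the translates $\Gamma+\xi$ with $|\xi|<\delta$. By the first inequality, the average of $\int_{\Gamma+\xi}(\kappa_t-1)_+dl_T$ tends to $0$ as $t\to1$. Let $t=t_i\to1$ and then $\delta\to0$.

\medskip\noindent
Step 2: the lower bound for $d_t$.

Apply Lemma \ref{comparison} (3) to $f=(\sqrt{\lambda_m}-1)_+$, whose integral is at most $Cs^\gamma$. Projecting the geodesic to $Y^\circ$, we find $x_1\in B_t(x,r)$ and $x_1'\in B_t(x',r)$ with
$$d^\circ(\Phi(x_1),\Phi(x_1'))\le d_t(x,x')+Cr.$$
The points $\Phi(x_1),\Phi(x_1')$ are within $d_Y$-distance $Cr$ of $\Phi(x),\Phi(x')$. So Step 1 gives
$$d_T(\Phi(x),\Phi(x'))\le d_t(x,x')+Cr^\alpha.$$
For $x,x'\in M^\circ$, letting $t=t_i\to1$ also gives $d^\circ\le d_T$. Hence $d^\circ=d_T$ on $Y^\circ$. As $Y^\circ$ is dense in the compact space $(Y,d_T)$, part (1) follows.

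\medskip\noindent
Step 3: the upper bound for $d_t$.

Let $t'\ge t$, and let $\lambda_m'$ be the largest eigenvalue at time $t'$. The function
$$f=\big(\kappa_t\sqrt{\lambda_m'}-1\big)_+\le(\kappa_t-1)_+\sqrt{\lambda_m'}+\big(\sqrt{\lambda_m'}-1\big)_+$$
has $\int f\,d\mu_{t'}\le Cs^{\gamma/2}$. This follows from the Cauchy-Schwarz inequality, Lemma \ref{lift} and Proposition \ref{tensor}, since $\Phi_*\mu_{t'}\le C\omega_T^m$. Apply Lemma \ref{comparison} (3) at time $t'$, and then Lemma \ref{lift} at time $t$ to the projected geodesic. We get $x_1\in B_{t'}(x,r)$ and $x_1'\in B_{t'}(x',r)$ with
$$d_t(x_1,x_1')\le d_{t'}(x,x')+Cr+C\sqrt{sL}.$$
By \eqref{holderdistance} at both times, $d_t(x,x_1)+d_t(x',x_1')\le C(r^\alpha+\sqrt{sL})$. Letting $t'=t_i\to1$, we obtain
$$d_t(x,x')\le d_T(\Phi(x),\Phi(x'))+C\big(r^\alpha+\sqrt{sL}\big).$$
Together with Step 2, this proves part (2).
\end{proof}

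\subsection{Dimension of subvarieties and of the singular set}

\begin{prop}\label{dimension}
An irreducible subvariety $Z\subset Y$ of dimension $k$ can be covered by $C_Zr^{-2k}|\log r|^k$ balls of $d_T$-radius $r$, for every $r\le\frac12$.
\end{prop}
\begin{proof}
We may assume that $k\ge1$ and $r$ is small. Constants may depend on $Z$. Choose an irreducible component $\tilde Z$ of $\Phi^{-1}(Z)$ that maps onto $Z$, and put $\Theta=[\tilde Z]\wedge\omega_0^{\dim\tilde Z-k}$. Then $\Phi_*\Theta=c_Z[Z]$, where $c_Z>0$ is the volume of a general fibre of $\tilde Z\to Z$.

Let $\{y_i\}\subset Z$ be a maximal $4r$-separated set, and choose $x_i\in M_{y_i}$. Take $t$ so close to $1$ that the error in Theorem \ref{main} (2) is at most $r/4$. Then the balls $B_t(x_i,r)$ are disjoint, and each lies over a chart. By Theorem \ref{main} (1) there is $\delta=r^C$ with $\{|z-y_i|<\delta\}\subset B_t(x_i,r/2)$. Apply Lemma \ref{mass} with $\chi=0$ and $h=\log(|z-y_i|^2+\delta^2)$. By Lelong's inequality on $Z$,
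$$c\le c_Z\int_{Z\cap\{|z-y_i|<\delta\}}(\ddb h)^k\le Cr^{-2k}|\log r|^k\int_{B_t(x_i,r)}\omega_t^k\wedge\Theta.$$
Now sum over $i$ and use $\int_M\omega_t^k\wedge\Theta=\int_M\eta_t^k\wedge\Theta\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (3) and (4)]
By Proposition \ref{dimension}, the upper Minkowski dimension of $Z$ is at most $2\dim_{\mathbb C}Z$. Its Hausdorff dimension is at least this number because $d_T\ge c\,d_Y$. This proves (3).

Let $m=n$. Then $\Phi$ is a modification of a normal space. By Zariski's main theorem, $Y\backslash Y^\circ$ is the set of points with positive dimensional fibre. It has complex dimension at most $n-2$, hence $d_T$-dimension at most $2n-4$. On compact subsets of $M^\circ$, Lemma \ref{basic} makes $\omega_t$ uniformly equivalent to $\omega_0$. The Evans-Krylov and Schauder estimates for \eqref{MA} then give smooth convergence.

Clearly $Y^\circ\subset\mathcal R$. For the converse we use \cite[Theorem 1.4]{LiSz}. It gives $\epsilon=\epsilon(n)$ such that $B(x,1)$ carries a holomorphic chart whenever $B(x,\epsilon^{-1})$ is a relatively compact ball in a K\"ahler manifold with $\Ric>-\epsilon$ and is $\epsilon$-close to the Euclidean ball in the Gromov-Hausdorff sense. Let $y\in\mathcal R$ and $x\in M_y$. By (2) and rescaling, there is a fixed $r>0$ such that $B_t(x,r)$ embeds holomorphically in $\mathbb C^n$ for all $t$ close to $1$. By Proposition \ref{fibre} this ball eventually contains the compact connected analytic set $M_y$. So $M_y$ is a point, and $y\in Y^\circ$.

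Finally, tangent cones taken along the same sequence of scales vary continuously along the interior of a minimal geodesic. This is proved in \cite{CoNa} for limit geodesics and in \cite{Deng} for all geodesics. So the regular points form a closed subset of the interior of the geodesic. Since $\mathcal R$ is open, a minimal geodesic with ends in $\mathcal R$ lies in $\mathcal R$, as in \cite[\S3.2]{LaTiZh}.
\end{proof}

\section{An example}

We now prove the last assertion of Theorem \ref{estimates}. Let $M$ be the blow-up of $\mathbb{C}P^1\times\mathbb{C}P^1$, with affine coordinates $(y,w)$, at the origin. It is the del Pezzo surface of degree $7$. Let $\Phi=y:M\to\mathbb CP^1$, let $\eta$ be the Fubini-Study form, and take any K\"ahler metric $\omega_0\in c_1(M)+[\Phi^*\eta]$. Then $T=1$, and $\Phi$ is the contraction \eqref{contraction}.

The only critical point of $\Phi$ is the origin of the chart $(w,y/w)$, in which $\Phi$ is the product of the coordinates. On the unit bidisc $\{|y|\le|w|\le1\}$ of this chart, $\Omega$ is comparable to $|w|^{-2}dA(y)\,dA(w)$, where $dA$ is Euclidean area. So by \eqref{limitMA},
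\begin{equation}\label{logmetric}
\omega_T\ \mbox{ is comparable to }\ \log(1/|y|)\,\ii dy\wedge d\bar y\quad\mbox{for }0<|y|\le\tfrac12.
\end{equation}
Fix $\gamma\le1$ valid in Propositions \ref{potential} and \ref{tensor}, and put
$$\delta=s^{\gamma/4},\qquad\ell=\log(1/\delta)=\gamma L/4.$$

\subsection{Scalar curvature}

The region $\{0<|y|\le\delta,\ \frac12\le|w|\le1\}$ has measure at least $c\delta^2$, which exceeds $\mu_t(\mathcal B_t)$ for small $s$. So it contains a point where $\lambda_1\le2$. At that point, by \eqref{logmetric} and $\omega_t^2\le Cs\,\Omega$,
$$2\ge\lambda_1=\frac{2\,\omega_T\wedge\omega_t}{\omega_t^2}\ge\frac{c\,\ell}s\,|\partial_w|^2_{\omega_t}.$$
Since $|\partial_w|_{\omega_0}\ge c$ there, we get $\tr_{\omega_t}\omega_0\ge c\ell/s$. By \eqref{continuity} the scalar curvature is $t^{-1}(\tr_{\omega_t}\omega_0-2)$, so it is at least $cL/s$ at this point.

\subsection{Diameter of the fibres}

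Let $D$ be the supremum of the $d_t$-diameters of the fibres. We test Lemma \ref{poincare} with
$$f=\zeta(|y|/\delta)\,g\big(\ell^{-1}\log|w|\big).$$
Here $g\in C_0^\infty(-1,0)$ is fixed and nonzero, and $\zeta$ is a fixed cut-off supported in $[0,1)$ and equal to $1$ on $[0,\frac12]$. The function $f$ is supported in $\{|y|<\delta<|w|<1\}$. For $|y|\le\delta/2$ and any constant $b$ we have $\int_{\delta<|w|<1}|f-b|^2|w|^{-2}dA(w)\ge c\ell$. Hence
\begin{equation}\label{variance}
\int_M|f-\bar f|^2d\mu_t\ge c\,\delta^2\ell .
\end{equation}

On the support of $f$,
$$\ii\partial f\wedge\bar\partial f\le C\delta^{-2}\ii dy\wedge d\bar y+C\ell^{-2}|w|^{-2}\ii dw\wedge d\bar w.$$
We wedge with $\omega_t$ and integrate. The first term contributes at most $Cs$, since the fibres have area at most $Cs$. For the second, restrict the inequality
$$\omega_t\le s\omega_0+\omega_T+\ddb(u_t-u_T)$$
to the section $\mathbb CP^1\times\{w\}$, whose $\omega_0$-area does not depend on $w\neq0$, and integrate against $\zeta(|y|/2\delta)$. By \eqref{logmetric} and Proposition \ref{potential}, the disc $\{|y|<\delta\}\times\{w\}$ has $\omega_t$-area at most $C(s+\delta^2\ell+s^\gamma)\le C\delta^2\ell$. So the second term contributes at most $C\ell^{-2}\cdot\ell\cdot\delta^2\ell=C\delta^2$. Dividing by $V_t\ge cs$, we obtain
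$$\int_M|\nabla f|^2_{\omega_t}\,d\mu_t\le C\delta^2/s.$$
Lemma \ref{poincare} and \eqref{variance} now give $D^2\ge cs\ell$, that is, $D\ge c\sqrt{sL}$. This completes the proof of Theorem \ref{estimates}.

\end{document}
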